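# On the deterministic computation of the structural data of rational matrices in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the finite Smith–McMillan form, the invariant orders at infinity and the minimal bases and indices of a rational matrix can be computed deterministically, over any field, with $\tilde O(N^\omega d)$ field operations. The input is any polynomial system matrix of size $N$ and degree $d$, and no minimality or properness condition is required. Up to logarithmic factors, this is the cost of multiplying two such matrices. The main step is a deterministic algorithm for the Smith form, for which this bound was known, as far as we are aware, only with randomization. The method also works over the integers: the determinant and the Smith form of a nonsingular $n\times n$ matrix with $d$-bit entries can be computed deterministically with $\tilde O(n^\omega d)$ bit operations.

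## 1. Introduction

The structural data of a rational matrix $G(\lambda)$ are its finite poles and zeros, its poles and zeros at infinity, and its minimal indices. They are usually obtained from a polynomial system matrix

$$P(\lambda)=\begin{bmatrix}A(\lambda)&B(\lambda)\\-C(\lambda)&D(\lambda)\end{bmatrix},\qquad G(\lambda)=D(\lambda)+C(\lambda)A(\lambda)^{-1}B(\lambda).\tag{1}$$

Rosenbrock [15] showed how to read the finite structure when $P(\lambda)$ is minimal. Verghese, Van Dooren and Kailath [23] recovered the remaining data for strongly irreducible systems in generalized state-space form. Amparan, Dopico, Marcaida and Zaballa [1] recovered minimal bases and indices under properness conditions, and applied this to large families of linearizations.

The purpose of this theory is computational: it reduces the problem to pencils, for which algorithms are available [22]. However, a matrix of size $N$ and degree $d$ gives a pencil of size about $Nd$. The cost is then of order $(Nd)^3$, or $(Nd)^\omega$ with fast matrix multiplication, although input and output have only $O(N^2d)$ coefficients. We ask whether, in exact arithmetic, all the structural data can be found for the price of one product of polynomial matrices, that is, $\tilde O(N^\omega d)$.

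Much is known. Deterministic algorithms with this cost exist for reduced forms [9, 13], minimal bases of polynomial matrices [24, 11], and determinants and Hermite forms [12]. The exception is the Smith form, which carries the partial multiplicities. Storjohann [18] reached $\tilde O(N^\omega d)$ with a Las Vegas algorithm. Deterministic methods give $\tilde O(N^{\omega+1}d)$ by modular elimination [16], or $\tilde O((Nd)^\omega)$ through the Frobenius form [17].

Over the integers the gap is wider. Unimodularity testing [14] and linear system solving [3] have been reduced deterministically to matrix multiplication. The corresponding reductions for the determinant [19] and the Smith form [4, 5] are Las Vegas. We know of no earlier deterministic reduction for either of them, nor for the polynomial Smith form.

This paper provides all three. Theorem 5.1 treats the Smith form of an arbitrary polynomial matrix. Theorem 5.3 deduces that all the structural data of $G(\lambda)$, together with its minimal bases, can be computed from any system matrix (1) with $\tilde O(N^\omega d)$ operations. Theorem 6.3 treats the determinant and the Smith form of nonsingular integer matrices.

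The idea is to run Strassen's block inversion [21] exactly. The Schur complements that appear are too large to be written entry by entry. But they are transfer function matrices of small order, so each can be stored through a minimal realization whose state matrix is in Smith form. For the inverse of a matrix, this storage scheme is Storjohann's outer product adjoint formula [20], closely related to the Smith massagers of [4, 5], and in those works it is found by random projections. Our main new tool, Theorem 3.4, makes a realization minimal without randomness. It allows us to add and multiply matrices without leaving this format. We also use the standard technique of partial linearization [9, 5], and Storjohann's algorithm for Smith forms modulo a single element [16].

Section 2 fixes the notation and states the results that we quote. Section 3 deals with minimal realizations, and Section 4 with their arithmetic. Rational matrices are treated in Section 5 and integer matrices in Section 6. Section 7 contains the conclusions.

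## 2. Preliminaries

Let $\mathbb F$ be any field. Throughout, $R$ is $\mathbb F[\lambda]$ or $\mathbb Z$, and $K$ is its field of fractions. We put $\theta=\lambda$ in the first case and $\theta=2$ in the second.

On $\mathbb Q$ we use the ordinary absolute value. On $\mathbb F(\lambda)$ we use $|f/g|=2^{\deg f-\deg g}$. For a matrix, $|X|$ is the largest absolute value of an entry, and $\lg X=\log_2\max(1,|X|)$. Thus $\lg$ is the degree when $R=\mathbb F[\lambda]$. Moduli are monic or positive, and integer remainders are nonnegative.

Costs count operations in $\mathbb F$, or bit operations. The notation $\tilde O$ hides a fixed power of the logarithm of the size parameters. We fix $2<\omega\le3$ such that $N\times N$ matrices over any commutative ring can be multiplied with $O(N^\omega)$ ring operations. For elements with $\lg\le h$, where $h\ge1$, products, divisions and extended gcds cost $\tilde O(h)$ [8].

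Given integers $\delta\ge N\ge1$, a computation is called **fast** if it is deterministic and costs $\tilde O(N^{\omega-1}\delta)$. This notion does not change if $N$ is replaced by $O(N)$ and $\delta$ by $\tilde O(\delta)$.

### 2.1. Structural data and system matrices

A matrix $X\in K^{m\times n}$ of rank $r$ is unimodularly equivalent to its Smith–McMillan form $\operatorname{Diag}(\epsilon_1/\psi_1,\dots,\epsilon_r/\psi_r,0)$. The fractions are irreducible, $\epsilon_i\mid\epsilon_{i+1}$ and $\psi_{i+1}\mid\psi_i$.

Let $\mathcal R(X)\subseteq(K/R)^{1\times n}$ be the $R$-module generated by the rows of $X$ modulo $R$. The Smith–McMillan form shows that

$$\mathcal R(X)\cong\mathcal R(X^T)\cong\bigoplus_i R/(\psi_i).$$

The *size* of a module $\bigoplus R/(a_i)$ is $\sum\lg a_i$, that is, its dimension over $\mathbb F$ or the logarithm of its cardinality. The size of $\mathcal R(X)$ is the *least order* $\nu(X)$. It does not increase on passing to a submatrix. For matrices over $R$ with $A$ nonsingular,

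$$\nu(D+CA^{-1}B)\le\lg\det A,\tag{2}$$

because the module on the left is a subquotient of $\mathcal R(A^{-1})$.

Now let $R=\mathbb F[\lambda]$. The invariant orders at infinity of $G(\lambda)$ are the orders at $0$ of the nonzero entries of the Smith–McMillan form of $G(1/\lambda)$. A polynomial basis of a rational subspace is *minimal* if the sum of its degrees is least. Equivalently, it is column reduced and has full rank at every point of $\overline{\mathbb F}$ [7]. The minimal indices of $G$ are the degrees in minimal bases of its right and left null-spaces. For a polynomial matrix with at most $N$ rows and columns and degree at most $d$, their sum is at most $Nd$ [23].

If $G=MW^{-1}$ with $M,W$ right coprime, then the $\epsilon_i$ are the invariant polynomials of $M$, and the nontrivial $\psi_i$ are those of $W$ [10, Section 6.5]. We will also need the following result.

**Theorem 2.1** ([1, Theorem 3.6(a)]). *In (1), assume that $A$ and $C$ are right coprime and that $A^{-1}B$ is proper. If $\begin{bmatrix}H_1\\H_2\end{bmatrix}$ is a right minimal basis of $P$, partitioned conformally, then $H_2$ is a right minimal basis of $G$, and the right minimal indices of $P$ and $G$ coincide.*

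### 2.2. Known algorithms

**Theorem 2.2** ([16, Chapter 7]). *Let $\sigma\in R$ be a nonzero nonunit and let $Z$ be a matrix over $R/(\sigma)$ with $O(q)$ rows and columns. Invertible matrices $P,Q$ such that $PZQ$ is diagonal can be computed deterministically at cost $\tilde O(q^\omega\lg\sigma)$.*

A second call, applied to $P$, gives $P^{-1}$.

**Theorem 2.3.** *Let $M$ be a matrix over $\mathbb F[\lambda]$ with at most $N$ rows and columns and degree at most $d$, where $d\ge1$. The following can be computed deterministically with $\tilde O(N^\omega d)$ operations.*

(a) *A right minimal basis of $M$* [24, 11].

(b) *A row reduced basis, of degree at most $d$, of the module generated by the rows of $M$* [13].

The *column weight* of a matrix over $R$ is the sum of the values of $\lg$ on its columns. The *row weight* is defined in the same way. If $T=\operatorname{Diag}(t_j)$, then $Y\bmod T$ means that the $j$th column of $Y$ is reduced modulo $t_j$. The next lemma is the usual partial linearization. It will also be used in transposed form.

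**Lemma 2.4.** *For matrices over $R$ with at most $N$ rows and columns, the following computations are fast.*

(a) *The product $UV$, if $U$ has row weight at most $\delta$ and $V$ has column weight at most $\delta$.*

(b) *The product $VY\bmod T$, if $V$ has column weight at most $\delta$, $\sum\lg t_j\le\delta$, and $Y$ is reduced modulo $T$.*

**Proof.** Put $h=\lceil\delta/N\rceil$ and $z=\theta^h$.

For (a), expand the rows of $U$ and the columns of $V$ in base $z$. This gives at most $2N$ rows and $2N$ columns of digits. Their product costs $\tilde O(N^\omega h)$, and $UV$ is assembled from it by shifts and additions.

For (b), write the columns of $V$ as $v_i=\sum_e z^ev_{ie}$, and let $\bar V$ have columns $v_{ie}$. Let $\bar Y$ have rows $z^ey_i\bmod T$, where $y_i$ is the $i$th row of $Y$. There are at most $2N$ such rows, and each follows from the preceding one at cost $\tilde O(\delta)$. Now $VY\equiv\bar V\bar Y\bmod T$, and (a) applies. ∎

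## 3. Minimal realizations with diagonal state matrix

In this section we show that a realization with diagonal state matrix can be made minimal fast. No factorization into primes is used.

**Definition 3.1.** A *realization* of $X\in K^{m\times n}$ is a triple $(V,S,U)$ of matrices over $R$ such that $S=\operatorname{Diag}(s_1,\dots,s_r)$ is nonsingular and

$$X\equiv VS^{-1}U=\sum_{i=1}^r\frac{v_iu_i}{s_i}\pmod{R^{m\times n}}.$$

The column $v_i$ and the row $u_i$ are kept reduced modulo $s_i$. The *order* of the realization is $\sum\lg s_i$. The realization is

- *bounded* if $m,n,r\le N$ and its order is at most $\delta$;
- *ordered* if $s_{i+1}\mid s_i$ for all $i$;
- *independent* if the natural surjection $\bigoplus R/(s_i)\to\mathcal R(S^{-1}U)$ is bijective;
- *minimal* if $s_1,\dots,s_r$ are the nonunit denominators $\psi_i$ of $X$, in their order.

Terms with $s_i=1$ may be added or discarded freely.

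**Lemma 3.2.** *A bounded realization can be transformed fast into an ordered one, without changing its order or the module $\mathcal R(S^{-1}U)$. In particular, independence is preserved.*

**Proof.** Consider two terms with moduli $s,t$, and write $g=\gcd(s,t)=as+bt$. Then

$$\begin{bmatrix}a&b\\-t/g&s/g\end{bmatrix}\begin{bmatrix}s&0\\0&t\end{bmatrix}\begin{bmatrix}1&-bt/g\\1&as/g\end{bmatrix}=\begin{bmatrix}g&0\\0&st/g\end{bmatrix}.$$

Both outer factors are unimodular. Multiply the two rows of $U$ by the left factor and the two columns of $V$ by the right factor. This replaces $s,t$ by their gcd and lcm, at cost $\tilde O(N(1+\lg s+\lg t))$. It preserves the order and $\mathcal R(S^{-1}U)$.

At every prime, this operation replaces two exponents by their minimum and maximum. A sorting network therefore sorts the exponents of all primes simultaneously. Batcher's network [2] has $O(\log^2N)$ layers of disjoint comparisons, and each layer costs $\tilde O(N\delta)$.

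Finally, independence means that the size of $\mathcal R(S^{-1}U)$ equals the order, so it is preserved. ∎

The next lemma is the central one. The terms are absorbed in groups of doubling length, so that a long group has a small common modulus. The part of the current module that exceeds this modulus is not affected by the new group.

**Lemma 3.3.** *A bounded realization can be transformed fast into an ordered and independent realization of the same matrix, without changing $\mathcal R(S^{-1}U)$.*

**Proof.** By Lemma 3.2 we may assume that the realization is ordered and has no unit modulus. Then $\lg s_i\le\delta/i$. Write it as $\sum v_ic_i$, with $c_i=u_i/s_i\in(K/R)^{1\times n}$.

For $q=1,2,4,\dots$ we absorb the terms with $q\le i<2q$. Assume that the terms with $i<q$ have been replaced by an ordered independent realization $\sum v_i'b_i$ of their sum, and that

$$\mathcal M=\bigoplus Rb_i=Rc_1+\dots+Rc_{q-1}.$$

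Let $(\varphi_i)$ be the annihilator of $b_i$. After discarding zeros, there are fewer than $q$ elements $b_i$, and $\sum\lg\varphi_i\le\delta$.

Put $\sigma=s_q$. It annihilates all the new $c_i$, and $\lg\sigma\le\delta/q$. Consequently, $O(N/q)$ products or diagonalizations of size $O(q)$ over $R/(\sigma)$ cost

$$\tilde O\big((N/q)\,q^\omega\,(\delta/q)\big)=\tilde O(Nq^{\omega-2}\delta),\tag{3}$$

which is fast.

*Step 1: separation of the large part.* Write $\varphi_i=\alpha_i\beta_i$, where $\alpha_i$ collects the full powers of those primes whose exponent is larger in $\varphi_i$ than in $\sigma$. Explicitly,

$$\alpha_i=\gcd\big(\varphi_i,\ (\varphi_i/\gcd(\varphi_i,\sigma))^e\big)\quad\text{for any } e\ge\lg\varphi_i,$$

and the power is computed modulo $\varphi_i$. Then $\alpha_i$ and $\beta_i$ are coprime, and $\beta_i\mid\sigma$. Moreover, $\gamma_i=\gcd(\alpha_i,\sigma)$ is coprime to $\sigma/\gamma_i$.

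By the Chinese remainder theorem, $b_i=a_i+b_i'$, where $a_i,b_i'\in Rb_i$ have annihilators $(\alpha_i)$ and $(\beta_i)$. Put $\mathcal A=\bigoplus Ra_i$ and $e_i=(\alpha_i/\gamma_i)a_i$. The elements of $\mathcal A$ annihilated by $\sigma$ form the module

$$\mathcal E=\bigoplus Re_i\cong\bigoplus R/(\gamma_i).$$

This step costs $\tilde O(N\delta)$.

*Step 2: construction of a complement.* Multiplication by $\sigma$ identifies the rows annihilated by $\sigma$ with rows over $R/(\sigma)$. With this identification, let $E$ have rows $e_i$, and let $H$ have as rows the $b_i'$ and the new $c_i$. The matrix $\begin{bmatrix}E\\H\end{bmatrix}$ has $q'\le3q$ rows.

First we compute a matrix $\begin{bmatrix}\hat E\\\hat H\end{bmatrix}$ with $q'$ columns and the same column module. To do so, we append $q'$ columns at a time to the current $q'\times q'$ matrix and apply Theorem 2.2. After multiplication by $Q$, only the first $q'$ columns can be nonzero. The cost is (3). Since the column modules are equal, the rows of the two matrices satisfy the same linear relations.

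Each $R/(\gamma_i)$ is a direct summand of $R/(\sigma)$, and this ring is self-injective. Hence the row module of $\hat E$, which is isomorphic to $\mathcal E$, is injective. It is therefore a direct summand of the ambient free module, and there is a matrix $Z$ with

$$\hat EZ\hat E=\hat E.$$

To find one, diagonalize $\hat E$. The equation for the diagonal matrix is solvable, so $xyx=x$ has a solution $y$ for each diagonal entry $x$. Each of these is a linear congruence.

The map $x\mapsto xZ\hat E$ is a projection onto the row module of $\hat E$. Put $T=\hat HZ$. The rows of $\hat H-T\hat E$ lie in the kernel of this projection. By equality of the relations, the module $\mathcal F$ generated by the rows of $H-TE$ satisfies $\mathcal E\cap\mathcal F=0$. Since $\sigma\mathcal F=0$, we get $\mathcal A\cap\mathcal F=0$. Thus

$$\mathcal M+\sum_{q\le i<2q}Rc_i=\mathcal A\oplus\mathcal F.$$

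Now compute a diagonal form $P(\hat H-T\hat E)Q=\Delta$. Again by equality of the relations, the rows $f_j$ of $P(H-TE)$ satisfy $\mathcal F=\bigoplus Rf_j$. The annihilator of $f_j$ is generated by $\sigma/\gcd(\sigma,\Delta_{jj})$. All of this costs (3).

*Step 3: update.* Let $f$ be the matrix with rows $f_j$. The identities

$$b_i=a_i+b_i',\qquad H=TE+P^{-1}f,\qquad e_i=(\alpha_i/\gamma_i)a_i$$

express the old generators in terms of the $a_i$ and the $f_j$. Let $Y$ be the coefficient matrix, with each column reduced modulo the annihilator of the corresponding new generator. These moduli have total $\lg$ at most $\delta$, because the sum $\mathcal A\oplus\mathcal F$ is a quotient of $\bigoplus R/(s_i)$.

The new columns of $V$ are obtained by multiplying the old ones by $Y$. This is fast by Lemma 2.4(b). Lemma 3.2 then restores the ordering. There are $O(\log N)$ values of $q$, which proves the lemma. ∎

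**Theorem 3.4.** *A minimal realization of $X$ can be computed fast from any bounded realization of $X$.*

**Proof.** By Lemma 3.3, assume that $(V,S,U)$ is independent. Then $U$ maps $R^n$ onto $\bigoplus R/(s_i)$. Otherwise, a nonzero homomorphism from the cokernel to $K/R$ would give a nontrivial relation $\sum y_iu_i/s_i\equiv0$.

It follows that the columns of $X$ and those of $VS^{-1}$ generate the same module modulo $R$. Apply Lemma 3.3 to $(U^T,S,V^T)$. The resulting moduli are the invariant factors of $\mathcal R(S^{-1}V^T)=\mathcal R(X^T)$. Transposing back gives a minimal realization. ∎

## 4. Arithmetic with matrices of bounded order

A realization determines a matrix only modulo $R$. We now add the missing information, and show that the resulting format supports fast products and inverses.

**Definition 4.1.** An *approximation of precision $p$* of $X$ is a matrix $\tilde X$ over $\theta^{-p}R$ with $|X-\tilde X|\le2^{-p}$. A *description* of $X$ consists of a minimal realization and an approximation of precision $3$.

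Fix also $k\le N$ and $b\ge1$ with $kb\le\delta$. We call $X$ *admissible* if it has at most $N$ rows and at most $k$ columns, $\nu(X)\le\delta$, and $|X|\le2^b$.

For a realization $(V,S,U)$, put $X'=X-VS^{-1}U$. This matrix has entries in $R$, but they may be very large. We never write it down.

**Lemma 4.2.** *Given a description of an admissible matrix $X$, the following can be computed fast.*

(a) *An approximation of $X$ of any precision $p=O(b+\log N)$.*

(b) *The product $X'W\bmod T$, where $T=\operatorname{Diag}(t_j)$ has size at most $N$, $\sum\lg t_j\le\delta$, and $W$ is reduced modulo $T$.*

**Proof.** Put $h=\lceil\delta/N\rceil$ and $z=\theta^h$. Expand $v_i=\sum_{e<\ell_i}z^ev_{ie}$, where $\ell_i=\lfloor(\lg s_i)/h\rfloor+1$. Then $\sum\ell_i\le2N$. Divide with remainder:

$$z^eu_i=s_iq_{ie}+r_{ie}.$$

Let $\bar V$ have columns $v_{ie}$, let $Q$ have rows $q_{ie}$, and let $\Phi$ have rows $r_{ie}/s_i$. The matrices $Q$ and $\Phi$ are not formed explicitly. We have $|\Phi|<1$ and $VS^{-1}U=\bar VQ+\bar V\Phi$. Hence

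$$X=X_0+\bar V\Phi,\qquad X'=X_0-\bar VQ,\tag{4}$$

where $X_0$ has entries in $R$ and $\lg X_0=O(b+h+\log N)$. In particular, $X_0$ has column weight $\tilde O(\delta)$.

(a) The base $\theta$ digits of $r_{ie}/s_i$ are those of $u_i/s_i$, shifted by $eh$ places. So one long division for each entry of $U$ gives $\Phi$ to precision $p'=p+h+O(\log N)$. Since $kp'=\tilde O(\delta)$, this costs $\tilde O(N\delta)$.

Lemma 2.4(a) then gives $\bar V\Phi$ with error at most $2^{-p-3}$. Subtract this from the given approximation of $X$ and round to $R$. The total error is at most $1/4$, so we obtain $X_0$ exactly. The first identity in (4) proves (a).

(b) We have $q_{i0}=0$ and $q_{ie}=zq_{i,e-1}+g_{ie}$. Here the rows $g_{ie}$ are base $z$ digits of $u_i/s_i$, so $|g_{ie}|<|z|$. Lemma 2.4(b) gives all the rows $g_{ie}W\bmod T$. The recurrence then gives $QW\bmod T$ in at most $2N$ steps, each of cost $\tilde O(\delta)$. Two more applications of Lemma 2.4(b) give $X_0W-\bar V(QW)\bmod T$. ∎

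**Lemma 4.3.** *Assume that all matrices below are given by descriptions and have compatible sizes.*

(a) *If $X$ and $Y^T$ are admissible, then $\nu(XY)\le6\delta$, and a minimal realization of $XY$ can be computed fast.*

(b) *If $Y$ is admissible too, a description of $XY$ can be computed fast.*

(c) *Descriptions of a sum of two admissible matrices, and of a submatrix of an admissible matrix, can be computed fast.*

**Proof.** (a) Write $X=X'+V_1S^{-1}U_1$ and $Y=Y'+V_2T^{-1}U_2$. Add trivial terms so that $S$ and $T$ have the same size. Compute $C=U_1V_2$ by Lemma 2.4(a). Write $C=C_++C_-$, with $C_+$ upper triangular and $C_-$ strictly lower triangular.

Both realizations are ordered. Therefore

$$\tilde C_+=TC_+T^{-1}\quad\text{and}\quad\tilde C_-=S^{-1}C_-S$$

have entries in $R$. The $i$th row of $\tilde C_+$ and the $i$th column of $\tilde C_-$ have $\lg$ at most $\lg(s_it_i)+O(\log N)$. So both matrices can be formed at cost $\tilde O(N\delta)$. Modulo $R$,

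$$XY\equiv(X'V_2)\,T^{-1}U_2+V_1S^{-1}(U_1Y')+V_1(ST)^{-1}(\tilde C_+U_2)+(V_1\tilde C_-)(ST)^{-1}U_2.$$

Each of the four products in parentheses is needed only modulo the adjacent diagonal matrix. The first two are given by Lemma 4.2(b), and the last two by Lemma 2.4(b). We obtain a realization with $O(N)$ terms and order at most $6\delta$. Theorem 3.4 makes it minimal.

(b) Use Lemma 4.2(a) to approximate $X$ and $Y$ to precision $b+O(\log N)$. Multiply the approximations by blocks of size $k$, and round. The cost is $\tilde O((N/k)k^\omega b)$, which is fast because $kb\le\delta$.

(c) Concatenate or restrict the realizations and apply Theorem 3.4. The approximations come from Lemma 4.2(a). ∎

Block matrices are assembled by padding with zeros and adding.

For a square matrix $A$ and disjoint index sets $I,J$, write

$$A(I|J)=A_{II}-A_{IJ}A_{JJ}^{-1}A_{JI},$$

with $A(I|\emptyset)=A_{II}$. By the quotient formula for Schur complements, if $S=A(I|J)$ and $I',J'\subseteq I$ are disjoint, then $S(I'|J')=A(I'|J\cup J')$.

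**Proposition 4.4.** *Let $A$ be a square matrix over $R$ whose principal minors are nonzero and have $\lg$ at most $\delta$. Let $S=A(I|J)$, of size $k$, be given by a description. Assume that all the matrices $S(I'|J')$ and their inverses have entries of absolute value at most $2^b$, where $b\ge1$. Then a description of $S^{-1}$ can be computed deterministically at cost $\tilde O(k^{\omega-1}(\delta+kb))$.*

**Proof.** Every matrix $A(I'|J')$ has least order at most $\delta$, by (2). So has its inverse, which is a submatrix of the inverse of a principal submatrix of $A$.

If $k=1$, the description gives $S$ as an explicit fraction, and we invert it. Otherwise, split $S$ into four blocks of nearly equal size. Compute recursively $X=S_{11}^{-1}$, and then $Y=(S_{22}-S_{21}XS_{12})^{-1}$. Both calls satisfy the hypotheses with the same $\delta$ and $b$. Then

$$S^{-1}=\begin{bmatrix}X+XS_{12}YS_{21}X&-XS_{12}Y\\-YS_{21}X&Y\end{bmatrix}.$$

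Put $\delta'=\delta+k(b+\lceil\log_2k\rceil)$. A call of size $k'$ performs a bounded number of operations from Lemma 4.3. They involve matrices of least order $O(\delta')$ with entries at most $2^{O(b+\log k)}$. Apart from its recursive calls, it therefore costs $\tilde O(k'^{\,\omega-1}\delta')$.

A level of the recursion has $O(k/k')$ calls of size about $k'$. Since $\omega>2$, it costs $\tilde O(k^{\omega-1}\delta')$. There are $O(\log k)$ levels. ∎

## 5. Structural data of rational matrices

We now take $R=\mathbb F[\lambda]$ and $d\ge1$. We begin with the Smith form, and then remove all assumptions on the system matrix.

**Theorem 5.1.** *Over any field, the Smith form of a polynomial matrix with at most $N$ rows and columns and degree at most $d$ can be computed deterministically with $\tilde O(N^\omega d)$ field operations.*

**Proof.** Apply Theorem 2.3(b) first to the rows and then to the columns. We obtain a nonsingular column reduced matrix $A$, of degree at most $d$, with the same invariant polynomials. Multiply it on the left by the inverse of its highest column degree coefficient matrix. Then

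$$A=F\operatorname{Diag}(\lambda^{c_j}),\qquad 0\le c_j\le d,$$

with $F$ proper and $F(\infty)=I$.

For all disjoint $I,J$ we have $A(I|J)=F(I|J)\operatorname{Diag}(\lambda^{c_j})_{j\in I}$, and $F(I|J)$ is proper with value the identity at infinity. Hence all principal minors of $A$ are nonzero, $|A(I|J)|\le2^d$, and $|A(I|J)^{-1}|\le1$.

Proposition 4.4 applies to $S=A$, described by the empty realization and $A$ itself, with $b=d$ and $\delta=Nd$. The moduli of the resulting minimal realization of $A^{-1}$ are the nontrivial invariant polynomials of $A$. ∎

Minimal bases may have very unequal degrees. We therefore need a version of Theorems 2.3(a) and 5.1 in terms of weights.

**Lemma 5.2.** *Let $E$ be a polynomial matrix with $O(N)$ rows and columns and row weight $O(Nd)$. Its Smith form and a right minimal basis can be computed deterministically with $\tilde O(N^\omega d)$ operations. The basis has column weight $O(Nd)$.*

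**Proof.** Put $z=\lambda^d$. Write the $i$th row of $E$ as $\sum_{e=0}^{\ell_i}z^eE_{ie}$, with $\deg E_{ie}<d$ and $\sum\ell_i=O(N)$. Consider the equations

$$z\xi_{i,e+1}-\xi_{ie}+E_{ie}v=0,\qquad0\le e\le\ell_i,$$

where $\xi_{i0}=\xi_{i,\ell_i+1}=0$. Their coefficient matrix $\hat E$, in the unknowns $(\xi,v)$, has size $O(N)$ and degree at most $d$.

In the equations with $e\ge1$, the coefficient matrix of $\xi$ is unimodular. Also, for fixed $i$, the combination of the equations with multipliers $z^e$ is the $i$th row of $Ev=0$. Hence $\hat E$ is unimodularly equivalent to $\operatorname{Diag}(I,E)$, and Theorem 5.1 gives the Smith form of $E$.

Now order the equations so that those with $e<\ell_i$ come first. Then $\hat E$ is a system matrix (1), with transfer function matrix $\operatorname{Diag}(z^{-\ell_i})E$. Its block $A$ is bidiagonal with diagonal entries $z$, so $A^{-1}B$ is strictly proper. The unimodular submatrix found above shows that $A$ and $C$ are right coprime.

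By Theorem 2.1, deleting the rows corresponding to $\xi$ from a right minimal basis of $\hat E$ gives a right minimal basis of $E$ with the same degrees. Theorem 2.3(a) finishes the proof. ∎

**Theorem 5.3.** *Let $P(\lambda)$ in (1) be any polynomial system matrix over any field, with at most $N$ rows and columns and degree at most $d$. The following data of its transfer function matrix $G(\lambda)$ can be computed deterministically with $\tilde O(N^\omega d)$ field operations:*

(a) *a right and a left minimal basis, and hence the minimal indices;*

(b) *the finite Smith–McMillan form;*

(c) *the invariant orders at infinity.*

**Proof.** Let $G$ be $p\times m$. Compute a minimal basis of the left null-space of $\begin{bmatrix}A\\-C\end{bmatrix}$, and write it by rows as $\begin{bmatrix}Y&Q\end{bmatrix}$. It has $p$ rows and row weight at most $Nd$, and $YA=QC$. The matrix $Q$ is nonsingular, because $wQ=0$ implies $wYA=0$ and hence $w\begin{bmatrix}Y&Q\end{bmatrix}=0$.

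By Lemma 2.4(a) we can compute

$$E=\begin{bmatrix}Y&Q\end{bmatrix}\begin{bmatrix}B&0\\D&-I_p\end{bmatrix}=Q\begin{bmatrix}G&-I_p\end{bmatrix},$$

which has row weight $O(Nd)$.

(a) The first $m$ columns of $E$ form $QG$, which has the same right null-space as $G$. Lemma 5.2 gives a right minimal basis. A left one is obtained by starting from $P^T$.

(b) Use Lemma 5.2 to compute a right minimal basis $\begin{bmatrix}W\\M\end{bmatrix}$ of $E$, with $W$ of size $m\times m$. It spans the graph of $G$ and has full rank at every point. Hence $G=MW^{-1}$ is a right coprime fraction. Both $W$ and $M$ have column weight $O(Nd)$. Lemma 5.2, applied to their transposes, gives their Smith forms. These determine the Smith–McMillan form of $G$.

(c) Let $c_j$ be the column degrees of the basis in (b), and put

$$\begin{bmatrix}\hat W(\lambda)\\\hat M(\lambda)\end{bmatrix}=\begin{bmatrix}W(1/\lambda)\\M(1/\lambda)\end{bmatrix}\operatorname{Diag}(\lambda^{c_j}).$$

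This polynomial matrix has full rank at every nonzero point. It also has full rank at $0$, because the basis is column reduced. Thus $G(1/\lambda)=\hat M\hat W^{-1}$ is right coprime. As in (b), we compute its Smith–McMillan form, and read the orders at $0$. ∎

## 6. Determinants and Smith forms of integer matrices

In Theorem 5.1, column reduction made the inverses of all the Schur complements small. Over $\mathbb Z$ we need a substitute for that step.

**Example 6.1.** Let $A$ be bidiagonal, with ones on the diagonal and $-2^d$ above it. Then $\det A=1$, but the entries of $A^{-1}$ have $\Theta(n^3d)$ bits in total. A description of $A^{-1}$ is too large to be written.

We will eliminate the variables in groups of geometrically decreasing size, while allowing the bound $b$ to grow geometrically. The groups are selected by the next lemma. It is a weak but rapidly computable form of the restricted invertibility principle of Bourgain and Tzafriri [6]. We write $\|\cdot\|$ for the spectral norm and $\preceq$ for the positive semidefinite order.

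**Lemma 6.2.** *There is an absolute constant $c$ with the following property. Let $S$ be a real symmetric positive definite $k\times k$ matrix, and let $b\ge\max(1,\log_2k)$ be an integer such that $\|S\|\le2^b$ and $\det S\ge2^{-kb}$. From an approximation of $S$ of precision $cb$ one can find, deterministically and with $\tilde O(k^\omega b)$ bit operations, a set $I$ of at least $k/2$ indices such that all eigenvalues of $S_{II}$ are at least $2^{-cb}$.*

**Proof.** We maintain a set $I$ and a power of two $\varepsilon$, and use the potential

$$\tau=\operatorname{tr}Q_*,\qquad Q_*=\varepsilon(S_{II}+\varepsilon\,\mathrm{Id})^{-1}.$$

Initially $I$ contains all indices and $\varepsilon=2^{-127b-6}$. The hypotheses imply that at most $k/64$ eigenvalues of $S$ are smaller than $2^{-127b}$. Each of the others contributes at most $1/64$ to $\tau$. So initially $\tau\le k/32$.

Put $\eta=2^{-17}$. Each round starts by computing a symmetric dyadic matrix $Q$ with

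$$(1-\eta)Q_*\preceq Q\preceq Q_*.$$

This costs $\tilde O(k^\omega b)$ as long as $\varepsilon\ge2^{-O(b)}$. Indeed, round $S_{II}+\varepsilon\,\mathrm{Id}$ symmetrically to precision $O(b)$ and clear the denominator. The result is an integer matrix with eigenvalues in $[1,2^{O(b)}]$. Its principal submatrices and their Schur complements have eigenvalues in the same interval. Proposition 4.4 and Lemma 4.2(a) give its inverse to precision $O(b)$. Since $Q_*\succeq2^{-O(b)}\mathrm{Id}$, we obtain $Q_*$ with a small relative error, and multiplication by $1-\eta/2$ gives $Q$.

Let $t=\operatorname{tr}Q$. If $t\le1/4$, we stop. In that case $\tau\le1/2$, so all eigenvalues of $S_{II}$ are at least $\varepsilon$. Otherwise, put

$$H=\{j\in I:(Q^2)_{jj}\ge Q_{jj}/4\}$$

and distinguish two cases.

*Case 1: $\sum_{j\in H}Q_{jj}<t/4$.* Since $(Q^2)_{jj}\le Q_{jj}$, we get $\operatorname{tr}Q^2\le t/2$. Hence $\operatorname{tr}Q_*^2\le0.6\,\tau$. We halve $\varepsilon$. Each eigenvalue $x$ of $Q_*$ becomes $x/(2-x)\le(x+x^2)/2$. So the new potential is at most $0.8\,\tau$.

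*Case 2: $\sum_{j\in H}Q_{jj}\ge t/4$.* We delete $s=\lceil t/1024\rceil$ indices from $I$, chosen as follows. Let $w_j$ be the $j$th column of $Q^{1/2}$, normalized to length one. Then

$$\sum_jQ_{jj}w_jw_j^T=Q\preceq\mathrm{Id},\qquad\langle w_i,w_j\rangle^2=\frac{Q_{ij}^2}{Q_{ii}Q_{jj}}.$$

Suppose that a set $J$ of fewer than $s$ indices has been chosen. Averaging over $j\in H$ with weights $Q_{jj}$ shows that some $j\in H$ satisfies

$$\sum_{i\in J}\langle w_i,w_j\rangle^2\le\frac{4|J|}{t}<2^{-8}.$$

We maintain these sums with error at most $2^{-9}$, and add to $J$ an index of $H$ with least computed sum. Its true sum is at most $2^{-7}$, so it was not already in $J$. The whole selection takes $O(k^2)$ operations on numbers of $O(b)$ bits.

When $|J|=s$, the Gram matrix $\Gamma$ of the chosen vectors satisfies $\|\Gamma-\mathrm{Id}\|_F^2\le s/64$. These vectors are independent, since $Q$ is nonsingular. Let $\Pi$ be the orthogonal projector onto their span, and let $\Theta=\sum_{j\in J}w_jw_j^T$. The nonzero eigenvalues of $\Theta$ are those of $\Gamma$. Hence the trace norm of $\Theta-\Pi$ is at most $\sqrt s\,\|\Gamma-\mathrm{Id}\|_F\le s/8$.

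For $j\in H$ we have $w_j^TQw_j=(Q^2)_{jj}/Q_{jj}\ge1/4$. Therefore

$$\operatorname{tr}(\Pi Q)\ge\operatorname{tr}(\Theta Q)-s/8\ge s/8.$$

Deleting $J$ replaces $Q_*$ by the Schur complement $Q_*(I\setminus J\,|\,J)$. The corresponding Schur complement of $Q$ has trace $t-\operatorname{tr}(\Pi Q)$. Schur complementation is monotone, so the new potential is at most

$$\frac{t-s/8}{1-\eta}\le t-\frac s8+2\eta t\le\tau-\frac s{16}.$$

In both cases $\tau$ is multiplied by at most $1-2^{-15}$. So there are $O(\log 2k)$ rounds, and $\varepsilon\ge2^{-O(b)}$ throughout. The total number of deleted indices is at most $16$ times the initial potential, hence at most $k/2$. ∎

**Theorem 6.3.** *Let $A\in\mathbb Z^{n\times n}$ be nonsingular, with $|A|\le2^d$ for an integer $d\ge1$. The determinant and the Smith form of $A$ can be computed deterministically with $\tilde O(n^\omega d)$ bit operations.*

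**Proof.** Put $G=A^TA$, $d'=2d+2\lceil\log_2n\rceil$ and $\delta=nd'$. Then $\|G\|\le2^{d'}$, and every principal minor of $G$ lies in $[1,2^\delta]$. We first compute a minimal realization of $G^{-1}$.

At each stage the indices are partitioned into an eliminated set $J$ and a remaining set $I$, with $k=|I|$. We hold descriptions of

$$S=G(I|J)\quad\text{and}\quad L=\begin{bmatrix}-G_{JJ}^{-1}G_{JI}\\ \mathrm{Id}\end{bmatrix},$$

where the rows of $L$ are placed in their original positions. By (2), both matrices have least order at most $\delta$. Initially $J=\emptyset$, $S=G$ and $L=\mathrm{Id}$.

Put $b=\lceil\delta/k\rceil$. Then $\|S\|\le2^{d'}\le2^b$ and

$$\det S=\det G/\det G_{JJ}\ge2^{-\delta}\ge2^{-kb}.$$

Lemmas 4.2(a) and 6.2 give $I'\subseteq I$, with $|I'|\ge k/2$, such that the eigenvalues of $S_{I'I'}$ lie in $[2^{-cb},2^b]$. The same holds for its principal submatrices and their Schur complements. So Proposition 4.4 gives a description of $X=S_{I'I'}^{-1}$ at cost $\tilde O(k^{\omega-1}\delta)$.

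Let $I''=I\setminus I'$, and split the columns of $L$ accordingly into $L'$ and $L''$. We move $I'$ to the eliminated set. The new matrices are

$$S_{\rm new}=S_{I''I''}-S_{I''I'}XS_{I'I''},\qquad L_{\rm new}=L''-L'XS_{I'I''}.$$

By the block inverse formula, the matrix $G_{JJ}^{-1}$, padded with zeros to size $n$, increases by $L'XL'^{\,T}$. Hence

$$G^{-1}=\sum_{\text{stages}}L'XL'^{\,T}.\tag{5}$$

A stage increases $\lg L$ by $O(\delta/k)$, and $k$ is at least halved at each stage. Thus $\lg L=O(\delta/k)$ at every stage. Consequently $L'$, $X$, $L'X$ and the other matrices in the updates are admissible with $N=n$, after multiplying $b$ and $\delta$ by absolute constants.

Lemma 4.3(b,c) gives descriptions of $L'X$, $S_{\rm new}$ and $L_{\rm new}$. Lemma 4.3(a) gives a minimal realization of $(L'X)L'^{\,T}$, of order $O(\delta)$. The entries of this last matrix are never formed. Each stage costs $\tilde O(n^{\omega-1}\delta)$, and there are $O(\log n)$ stages.

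Concatenate the realizations of the terms in (5) and apply Theorem 3.4. This gives a minimal realization $(V,\Sigma,U)$ of $G^{-1}$. Since $A^{-1}=G^{-1}A^T$, the triple $(V,\Sigma,UA^T)$, reduced modulo $\Sigma$ by Lemma 2.4(b), is a realization of $A^{-1}$. One more application of Theorem 3.4 gives the nontrivial invariant factors of $A$. Their product is $|\det A|$.

It remains to find the sign. One of the first $\delta+1$ odd primes does not divide $|\det A|$, and a remainder tree finds it at cost $\tilde O(\delta)$ [8]. Computing $\det A$ modulo that prime determines the sign. The total cost is $\tilde O(n^{\omega-1}\delta)=\tilde O(n^\omega d)$. ∎

## 7. Conclusions

All the structural data of a rational matrix, together with its minimal bases, can be computed from any of its polynomial system matrices at essentially the cost of one polynomial matrix product. The algorithm is deterministic and works over every field. Its basis is that minimal realizations with diagonal state matrix can be added, multiplied and reduced in matrix multiplication time. Combined with a selection of well conditioned pivot blocks, the same arithmetic gives deterministic reductions of the integer determinant and Smith form to matrix multiplication.

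The results concern exact arithmetic. The bounds over $\mathbb F[\lambda]$ count field operations, and we make no claim about stability in floating point. We do not compute unimodular transformations to the Smith form, and Theorem 6.3 assumes that the matrix is nonsingular. Extending it to integer matrices of unknown rank is a natural next problem.
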